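\documentclass[11pt,reqno]{amsart}
\usepackage{amsthm, amsfonts, amssymb}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{prp}[dfn]{Proposition}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{cor}[dfn]{Corollary}
\newtheorem*{problem}{Stability Problem}
\newtheorem*{mainprp}{Proposition}
\newtheorem*{mainthm}{Theorem}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem{exa}{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\SAut}{\mathrm{SAut}}
\newcommand{\IA}{\mathrm{IA}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\chr}{\mathrm{char}}

\begin{document}

\title{Homology of the automorphism groups of free Lie algebras}
\author{Claude}
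\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A_n$ be the free Lie algebra of rank $n$ over an infinite field $F$.
We prove that the inclusion $\GL_n(F)\to\Aut(A_n)$ is an isomorphism on
integral homology, in every degree and for every $n$. Hence the groups
$\Aut(A_n)$ satisfy homological stability, the first obstruction is Milnor
$K$-theory, and the stable plus construction gives the Quillen $K$-theory
of $F$. The same holds for the free algebras of any Schreier variety.
The proof rests on the contractibility of an analogue of Outer space.
\end{abstract}

\maketitle

\section{Introduction}

The automorphism groups of free objects often have homology which, in a
given degree, does not depend on the rank once the rank is large. For
vector spaces over an infinite field $F$, Suslin showed that
$H_d(\GL_n(F),\Z)$ is independent of $n$ for $n\ge d$, and that the last
unstable contribution is the Milnor group $K_d^M(F)$ \cite{Su}. For free
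groups, stability in a linear range is due to Hatcher and Vogtmann
\cite{HV}, building on the Outer space of Culler and Vogtmann \cite{CV}.
Galatius identified the limit with the homology of the infinite symmetric
group \cite{Ga}.

The same questions arise in any variety of algebras, where the limit is
the subject of the algebraic $K$-theory of Lawvere theories \cite{BS}.

\begin{problem}
Let $A_n$ be the free algebra of rank $n$ in a given variety of algebras
over $F$. Is $H_d(\Aut(A_n),\Z)$ independent of $n$ for large $n$, and if
so, what is it?
\end{problem}

We solve this problem for Lie algebras over any infinite field. More
generally we solve it for all \emph{Schreier varieties}, those in which
subalgebras of free algebras are free. Lie algebras form such a variety by
the theorem of Shirshov and Witt \cite{Sh,Wi}. Other examples are the
varieties of all non-associative algebras, of commutative or
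anticommutative non-associative algebras, and of pre-Lie algebras in
characteristic zero (see \cite{DU}).

Generators of $\Aut(A_n)$ were found by Cohn for Lie algebras \cite{Co}
and by Lewin for Schreier varieties \cite{Le}. Defining relations were
found by Umirbaev \cite{Um1}. These results bear on $H_1$ and $H_2$, and
for $n\ge 3$ we know of no computation of the higher homology. The closest
earlier computations concern other groups: the automorphism group of
$F[x,y]$, treated by Alperin \cite{Al}, and the groups $\SL_n(F[t])$,
treated by Soul\'e \cite{So} and Knudson \cite{Kn}. They use a tree or a
building on which the group acts.

Our substitute for the building is a polyhedral complex $X_n$. Its points
are the degree functions on $A_n$ obtained by choosing a basis and giving
weights to its members. Lamy and Przytycki introduced the corresponding
space for tame automorphisms of polynomial rings \cite{LP}.

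\begin{mainprp}
For a Schreier variety over any field, $X_n$ is contractible for all $n$.
\end{mainprp}

A degree function which dominates the standard one determines a map of
associated graded algebras. By the Schreier property, the kernel of this
map is generated by part of a basis, and lowering the weights of that part
gives a canonical direction of descent. This step is modelled on Stallings'
folding of graphs \cite{St}.

Let $\pi:\Aut(A_n)\to\GL_n(F)$ send an automorphism to its linear part.
Put $\SAut(A_n)=\pi^{-1}(\SL_n(F))$ and $\IA(A_n)=\ker\pi$.

\begin{mainthm}
Let $A_n$ be the free algebra of rank $n$ in a Schreier variety over $F$.
\par{\rm (i)} If $F$ is infinite, the inclusions
\[
\GL_n(F)\to\Aut(A_n),\qquad \SL_n(F)\to\SAut(A_n)
\]
are isomorphisms on integral homology in all degrees.
\par{\rm (ii)} If $F$ is infinite, then
$H_d(\Aut(A_n),\Z)\to H_d(\Aut(A_{n+1}),\Z)$ is bijective for $d\le n$,
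and there is an exact sequence
\[
H_n(\Aut(A_{n-1}),\Z)\to H_n(\Aut(A_n),\Z)\to K_n^M(F)\to 0.
\]
\par{\rm (iii)} If $F$ is arbitrary and $k$ is a field with
$\chr(k)\ne\chr(F)$, then $H_d(\IA(A_n),k)=0$ for all $d>0$.
\end{mainthm}

Over a finite field of characteristic $p$, part (iii) solves the problem
after inverting $p$; we do not determine the $p$-primary part. We also do
not solve the problem for polynomial algebras or free associative algebras.
These varieties are not Schreier, and the proposition fails for them
(Remark \ref{wild}).

We use the following conventions. An algebra is an $F$-vector space with
finitely many multilinear operations, each with at least two arguments. No
unit is assumed. For an algebra $C$, the span of the values of all
operations is denoted by $C^2$. A variety is assumed to contain a nonzero
algebra and to be defined by multihomogeneous identities; the latter is
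automatic if $F$ is infinite. We fix a Schreier variety and write $A=A_n$,
with standard basis $x=(x_1,\dots,x_n)$, and $G=\Aut(A)$. A \emph{basis}
of a free algebra always means an ordered set of free generators. We have
$A=\bigoplus A(m)$, where $m$ runs over $\N^n-\{0\}$ and $A(m)$ is the
finite-dimensional component of multidegree $m$. We put $|m|=\sum m_i$,
denote the unit vectors by $e_i$, and write $\deg$ for the usual degree
on $A$. Homology has integer coefficients unless others are indicated.

\section{Weighted bases}

A \emph{weighted free algebra} is a free algebra of finite rank, graded by
giving positive real degrees to the members of some basis. Its degrees
form a well-ordered set. So if $C$ is a graded subalgebra, induction on the
degree shows that homogeneous elements which span $C/C^2$ generate $C$.

The Schreier property is used only in part (ii) of the next lemma, which
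is a graded form of the classical Nielsen property (cf.\ \cite{Le}).

\begin{lem}\label{kernel}
{\rm (i)} Any $r$ generators of a free algebra of rank $r$ form a basis.
\par{\rm (ii)} Let $\phi:B\to B'$ be a graded homomorphism of weighted
free algebras. Then $B$ has a homogeneous basis
$y_1,\dots,y_r,z_1,\dots,z_s$ such that $\ker\phi$ is the ideal generated
by the $z_j$.
\end{lem}
\begin{proof}
(i) A surjective endomorphism preserves the ideal $I_c$ spanned by the
monomials of degree greater than $c$. It is surjective, hence bijective,
on the finite-dimensional quotient by $I_c$. So its kernel lies in
$\bigcap_c I_c=0$.

(ii) The graded subalgebra $C=\phi(B)$ is free, and its rank is
$r=\dim C/C^2$. Choose homogeneous elements $y_1,\dots,y_r,z_1',\dots,z_s'$
representing a vector space basis of $B/B^2$, such that the $\phi(y_i)$
span $C/C^2$. The $\phi(y_i)$ generate $C$, so they form a basis by (i).
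Therefore $\phi$ maps the subalgebra $E$ generated by the $y_i$
isomorphically onto $C$. Take $p_j\in E$ in the same graded component as
$z_j'$ with $\phi(p_j)=\phi(z_j')$, and put $z_j=z_j'-p_j$. The $y_i$ and
$z_j$ generate $B$, so they form a basis. Now $B$ is the direct sum of $E$
and the ideal generated by the $z_j$. The map $\phi$ is injective on the
first summand and zero on the second.
\end{proof}

\begin{dfn}
Let $f$ be a basis of a free algebra of rank $n$ and let $u\in\R^n$. For
an element $a\ne0$, let $\nu_{f,u}(a)$ be the maximum of $m\cdot u$ over
the multidegrees $m$ which occur when $a$ is written in the basis $f$. Put
$\nu_{f,u}(0)=-\infty$. The weights $u_i$ may have any sign.
\end{dfn}

\begin{lem}\label{compare}
We have $\nu_{f,u}\le\nu_{f',u'}$ if and only if $\nu_{f,u}(f_i')\le u_i'$
for all $i$, that is, if and only if
\begin{equation}\label{ineq}
m\cdot u\le u_i'
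\end{equation}
whenever the multidegree $m$ occurs in $f_i'$ written in the basis $f$.
\end{lem}
\begin{proof}
Necessity follows by evaluating at $f_i'$. Conversely, the value of
$\nu_{f,u}$ on a product is at most the sum of its values on the factors.
So it is at most $m'\cdot u'$ on a monomial in $f'$ of multidegree $m'$.
Its value on a linear combination is at most the maximum of its values on
the terms.
\end{proof}

Suppose that all $w_i$ are positive and put $\nu=\nu_{f,w}$. The subspaces
$\{\nu\le c\}$ are finite-dimensional and filter $A$. The associated graded
algebra $\gr_\nu A$ is a weighted free algebra on the symbols $\bar f_i$,
which have degrees $w_i$. These are the degrees of
$\gr_\nu A/(\gr_\nu A)^2$, so $\nu$ determines $w$ up to order. Identifying
$\gr_\nu A$ with $A$ by $\bar f_i\mapsto f_i$, we also see that every
homogeneous basis of $\gr_\nu A$ with degrees $w_1,\dots,w_n$ is the
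symbol of a basis $f'$ with $\nu_{f',w}=\nu$.

The group $G$ acts on these functions by
$g\cdot\nu_{f,w}=\nu_{f,w}\circ g^{-1}=\nu_{gf,w}$. The stabilizer of
$\nu_{x,w}$ is
\begin{equation}\label{stab}
G_w=\Big\{g\in G:\ g(x_i)\in\bigoplus_{m\cdot w\le w_i}A(m)
\text{ for all }i\Big\}.
\end{equation}
Indeed, such a $g$ maps each finite-dimensional space $\{\nu_{x,w}\le c\}$
injectively into itself, hence onto itself.

Cut $[1,\infty)^n$ along the hyperplanes
\[
w_i=m\cdot w\quad(m\in\N^n,\ m\neq 0,e_i),\qquad w_i=c\quad(c\in\Z).
\]
Only finitely many of them meet a given compact subset, so we obtain a
decomposition into rational polytopes. It is invariant under permutation
of the coordinates, and
\[
D=\{w:\ 1\le w_1\le\dots\le w_n\}
\]
is a subcomplex. By \eqref{stab}, the group $G_w$ is constant on each open
cell and can only grow on passing to a face.

\begin{dfn}
Let $X_n$ be the quotient of $G\times D$, with $G$ discrete, in which
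$(g,w)$ and $(g',w)$ are identified when $g^{-1}g'\in G_w$.
\end{dfn}

Thus $X_n$ is a polyhedral complex with the weak topology. Each $G$-orbit
of cells contains exactly one cell of $D$, and the stabilizer of a cell
fixes it pointwise. The map $(g,w)\mapsto\nu_{gx,w}$ identifies $X_n$ with
the set of all functions $\nu_{f,w}$ with $w\in[1,\infty)^n$. For each
basis $f$, the map $w\mapsto\nu_{f,w}$ embeds $[1,\infty)^n$ as a
subcomplex.

\section{Homology of $G_w$}

The following lemma is a version of the center kills argument of Suslin
\cite{Su} and Nesterenko and Suslin \cite{NS}. The element $s$ in its proof
is used in the same way by Schlichting \cite{Sc}.

\begin{lem}\label{center}
Let $U=U^1\supseteq\dots\supseteq U^{R+1}=1$ be a central series whose
quotients $V_r=U^r/U^{r+1}$ are $F$-vector spaces.
\par{\rm (i)} If $k$ is a field with $\chr(k)\ne\chr(F)$, then
$H_q(U,k)=0$ for $q>0$.
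\par{\rm (ii)} Let $F$ be infinite and let a group $L$ act on $U$,
preserving the series. Suppose that there is a homomorphism $\tau$ from
$F^*$ to the center of $L$ such that $\tau(t)$ acts on $V_r$ as
multiplication by $t^r$. Then $H_*(L)\to H_*(L\ltimes U)$ is bijective.
\end{lem}
\begin{proof}
We may take $k$ to be a prime field. If $\chr(k)\ne\chr(F)$, then
$H_j(V_r,k)=0$ for $j>0$, and (i) follows from the
Lyndon--Hochschild--Serre spectral sequence.

For (ii) it suffices to show that $H_*(L,H_q(U,k))=0$ for all $q>0$ and
all prime fields $k$. By (i) we may assume $k\subseteq F$. The homology
$H_*(V_r,k)$ is naturally an exterior algebra on $V_r$, a divided power
algebra on $V_r$, or a tensor product of the two \cite[V.6]{Br}. Apply the
spectral sequences of the successive central extensions. They show that,
as an $F^*$-module, $H_q(U,k)$ has a finite filtration whose quotients are
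subquotients of modules
\begin{equation}\label{tensor}
V_{r_1}\otimes_k\dots\otimes_k V_{r_j},\qquad 1\le j\le q.
\end{equation}

Fix $M>qR$. As $F$ is infinite, there are $t_1,\dots,t_M\in F$ such that
$t_I=\sum_{i\in I}t_i$ is nonzero for every nonempty
$I\subseteq\{1,\dots,M\}$. Put
\[
s=-\sum_{I\ne\emptyset}(-1)^{|I|}\,\tau(t_I)\in\Z[L].
\]
On the module \eqref{tensor}, $\tau(t)$ acts as $\beta(t,\dots,t)$, where
$\beta$ is an operator-valued function of $e=r_1+\dots+r_j$ variables which
is additive in each of them. Here $1\le e<M$. In the expansion of
$\sum_I(-1)^{|I|}\beta(t_I,\dots,t_I)$, each term
$\beta(t_{i_1},\dots,t_{i_e})$ omits some index, so its total coefficient
is zero. Hence $s$ annihilates \eqref{tensor} and acts nilpotently on
$H_q(U,k)$. On the other hand, $s$ is a combination of central elements of
$L$ whose coefficients add up to $1$. So it induces the identity on
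$H_*(L,H_q(U,k))$, and this group is zero.
\end{proof}

Put $P_w=G_w\cap\GL_n(F)$. By \eqref{stab} this is a parabolic subgroup,
and $\pi(G_w)=P_w$.

\begin{prp}\label{local}
Let $w\in D$.
\par{\rm (i)} If $F$ is infinite and $H$ is $\GL_n(F)$ or $\SL_n(F)$, then
\[
H_*(P_w\cap H)\to H_*(G_w\cap\pi^{-1}(H))
\]
is bijective.
\par{\rm (ii)} If $\chr(k)\ne\chr(F)$, then $H_q(G_w\cap\IA(A),k)=0$ for
$q>0$.
\end{prp}
\begin{proof}
Moving $w$ inside its open cell, we may assume that it is rational. Let
$\mu$ be the mean of the $w_i$. Choose an integer $c>0$ such that the
numbers $a_i=c(w_i-\mu)$ are integers. For each of the finitely many pairs
$(i,m)$ with $m\cdot w\le w_i$, put
\[
r(i,m)=a_i-m\cdot a=c\big(w_i-m\cdot w+\mu(|m|-1)\big).
\]
This is a non-negative integer. It is zero exactly when $m=e_j$ and
$w_j=w_i$.

It follows that $G_w$ preserves the filtration defined by $\nu=\nu_{x,a}$.
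It acts on the associated graded algebra through the block diagonal group
$L_w\subseteq P_w$, whose blocks correspond to the distinct values of the
$w_i$. For $r\ge1$ put
\[
U^r=\{g\in G_w:\ \nu(g(b)-b)\le\nu(b)-r\ \text{ for all }b\in A\}.
\]
By multilinearity it is enough to check this condition for
$b=x_1,\dots,x_n$. The $U^r$ are normal subgroups,
$[U^r,U^{r'}]\subseteq U^{r+r'}$, and $U^r=1$ for large $r$. Moreover
$G_w=L_w\ltimes U^1$.

Taking the component of weight $a_i-r$ in each $g(x_i)-x_i$ defines an
injective homomorphism
\begin{equation}\label{quot}
U^r/U^{r+1}\longrightarrow\bigoplus_{r(i,m)=r}A(m).
\end{equation}
It is also surjective. Indeed, an element of the right hand side defines
an endomorphism $g:x_i\mapsto x_i+p_i$ which preserves the
finite-dimensional spaces $\{\nu_{x,w}\le d\}$. Since $g-1$ lowers $\nu$,
it is nilpotent on each of them, so $g$ is an automorphism.

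Define $\tau(t)$ by $x_i\mapsto t^{-a_i}x_i$. It is central in $L_w$, it
has determinant $1$ because $\sum a_i=0$, and conjugation by it acts on
\eqref{quot} as $t^r$. The subgroups $U^1\cap\GL_n(F)$ and
$U^1\cap\IA(A)$ inherit central series whose quotients are the parts of
\eqref{quot} with $|m|=1$ and with $|m|\ge2$, respectively. Since
$\pi(U^1)$ is unipotent, we have
\begin{gather*}
G_w\cap\pi^{-1}(H)=(L_w\cap H)\ltimes U^1,\\
P_w\cap H=(L_w\cap H)\ltimes(U^1\cap\GL_n(F)).
\end{gather*}
By Lemma \ref{center}(ii), the inclusions of $L_w\cap H$ into these two
groups are homology isomorphisms. This proves (i). Part (ii) follows from
Lemma \ref{center}(i), because $G_w\cap\IA(A)=U^1\cap\IA(A)$.
\end{proof}

\section{Homology of $\Aut(A_n)$}

Let $Y\subseteq X_n$ be the set of those $\nu$ with $\nu\ge\deg$. By Lemma
\ref{compare},
\begin{equation}\label{Y}
\nu_{f,w}\in Y\iff w_i\ge\deg f_i\ \text{ for all }i.
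\end{equation}
Hence $Y$ is a subcomplex. Fix positive real numbers
$\lambda_1,\dots,\lambda_n$ which are linearly independent over $\Q$, and
define
\[
h(\nu_{f,w})=\sum_i\lambda_iw_i\qquad(w\in D).
\]
This function is affine on cells. It is non-constant on edges, since the
vertices of $D$ are rational. Only finitely many of its values on vertices
lie below a given bound. So $h$ is a Morse function in the sense of
Bestvina and Brady \cite{BB}. The \emph{descending link} of a vertex $v$ of
$Y$ is the part of its link coming from the cells of $Y$ on which $h$ is
maximal at $v$.

\begin{lem}\label{link}
The descending link of every vertex $v\ne\deg$ of $Y$ is contractible.
\end{lem}

The proof is given in Section \ref{proof}. We first draw the consequences.

\begin{prp}\label{contractible}
The complex $X_n$ is contractible.
\end{prp}
\begin{proof}
By \eqref{Y}, the minimum of $h$ on $Y$ is attained only at the vertex
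$\deg$. When the level passes a value taken on vertices, the sublevel set
changes, up to homotopy, by coning off the descending links of these
vertices \cite[Section 2]{BB}. By Lemma \ref{link} all nonempty sublevel
sets are contractible, and so is $Y$.

Since $G_{tw}=G_w$, multiplication by $t\ge1$ is a self-map of $X_n$
homotopic to the identity. A compact subset lies in finitely many cells,
so by \eqref{Y} it is carried into $Y$ when $t$ is large. Hence $X_n$ is
connected and all its homotopy groups vanish.
\end{proof}

\begin{thm}\label{main}
{\rm (i)} If $F$ is infinite, the maps
\[
H_*(\GL_n(F))\to H_*(\Aut(A_n)),\qquad H_*(\SL_n(F))\to H_*(\SAut(A_n))
\]
are bijective.
\par{\rm (ii)} If $\chr(k)\ne\chr(F)$, then $H_d(\IA(A_n),k)=0$ for $d>0$.
\end{thm}
\begin{proof}
Let $X'$ be the subcomplex $\GL_n(F)\cdot D$ of $X_n$. It is the quotient
of $\GL_n(F)\times D$ defined by the groups $P_w$. Along the segment from
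$w$ to $(1,\dots,1)$, the group $P_w$ is constant until the end point,
where it becomes $\GL_n(F)$. So these segments contract $X'$ to a point.

(i) Let $H$ be $\GL_n(F)$ or $\SL_n(F)$. Every $P_w$ contains the diagonal
matrices. Therefore the cells of $D$ represent both the $H$-orbits of cells
of $X'$ and the $\pi^{-1}(H)$-orbits of cells of $X_n$. Both complexes are
contractible, so the inclusion gives a map between the spectral sequences
\cite[VII.7]{Br}
\begin{align*}
{}'E^1_{p,q}&=\bigoplus_\sigma H_q(P_\sigma\cap H)
\ \Rightarrow\ H_{p+q}(H),\\
E^1_{p,q}&=\bigoplus_\sigma H_q(G_\sigma\cap\pi^{-1}(H))
\ \Rightarrow\ H_{p+q}(\pi^{-1}(H)).
\end{align*}
Here $\sigma$ runs over the $p$-cells of $D$, and $P_\sigma$, $G_\sigma$
are the groups at an interior point. By Proposition \ref{local}(i) the map
is bijective on the first page, hence on the abutments.

(ii) By Proposition \ref{local}(ii), the spectral sequence of the action
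of $\IA(A)$ on $X_n$, with coefficients in $k$, is concentrated in the row
$q=0$. So $H_*(\IA(A),k)\simeq H_*(X_n/\IA(A),k)$. Since $\pi(G_w)=P_w$,
the quotient is isomorphic to the contractible complex $X'$.
\end{proof}

We regard $\Aut(A_n)$ as a subgroup of $\Aut(A_{n+1})$ by fixing $x_{n+1}$,
and we denote the union of these groups by $\Aut_\infty$.

\begin{cor}
Let $F$ be infinite.
\par{\rm (i)} The map $H_d(\Aut(A_n))\to H_d(\Aut(A_{n+1}))$ is bijective
for $d\le n$, and the cokernel of $H_n(\Aut(A_{n-1}))\to H_n(\Aut(A_n))$
is $K_n^M(F)$.
\par{\rm (ii)} The group $\SAut(A_n)$ is perfect, and for $n\ge3$ its Schur
multiplier is $K_2(F)$.
\par{\rm (iii)} The map $B\GL_n(F)^+\to B\Aut(A_n)^+$ is a homotopy
equivalence for all $n$. In particular
$\pi_d(B\Aut_\infty^+)\simeq K_d(F)$ for $d\ge1$.
\end{cor}
\begin{proof}
The isomorphisms of Theorem \ref{main}(i) commute with stabilization. So
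(i) follows from Suslin's theorem \cite[3.4]{Su}, which is the same
statement for $\GL_n(F)$. Part (ii) follows from the corresponding
classical facts about $\SL_n(F)$. In (iii) both spaces have fundamental
group $F^*$. The map of universal covers is
$B\SL_n(F)^+\to B\SAut(A_n)^+$, which is a homology isomorphism of simply
connected spaces, hence a homotopy equivalence.
\end{proof}

The range in (i) cannot be improved in general, because
$K_n^M(\R)\neq0$ for all $n$.

\begin{cor}\label{finite}
If $F$ is finite of characteristic $p$, then $\GL_n(F)\to\Aut(A_n)$ is an
isomorphism on homology with coefficients in $\Z[1/p]$.
\end{cor}
\begin{proof}
By Theorem \ref{main}(ii), $\IA(A_n)$ is acyclic over $\Q$ and over
$\Z/\ell$ for all primes $\ell\ne p$, hence over $\Z[1/p]$. So $\pi$ is a
homology isomorphism with these coefficients, and so is its section.
\end{proof}

\begin{exa}
One cannot in general use integer coefficients in Corollary \ref{finite}.
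Take $F=\mathbb F_2$, $n=2$ and the variety of all non-associative
algebras. If $w_1=w_2$, then $G_w=\GL_2(F)$. If $w_1<w_2$, the elements of
$G_w$ have the form $(x_1,x_2)\mapsto(x_1,x_2+p(x_1))$. In both cases the
nonlinear part of $g(x_2)$ is a homomorphism on $G_w$. Since $X_2$ is simply
connected, $G$ is the colimit of the groups $G_w$ \cite[II.12]{BH}. So $G$
maps onto the infinite elementary abelian group $\bigoplus_{j\ge2}A(je_1)$.
\end{exa}

\begin{rem}\label{wild}
The complex $X_n$ is defined for any variety, and the groups $G_w$ always
consist of tame automorphisms. So connectedness of $X_n$ implies that all
automorphisms are tame, and Proposition \ref{contractible} contains the
theorems of Cohn and Lewin. For polynomial algebras and free associative
algebras in characteristic zero, the Nagata and Anick automorphisms are
wild \cite{SU,Um2}. In these varieties $X_3$ is therefore disconnected.
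\end{rem}

\section{Proof of Lemma \ref{link}}\label{proof}

Fix a vertex $v\ne\deg$ of $Y$, with weight vector $w\in D$, and put
$B=\gr_vA$. In this section a homogeneous basis $b$ of $B$ is always
ordered so that $b_i$ has degree $w_i$. Since $\deg\le v$, the identity of
$A$ induces a graded homomorphism
\[
\phi:B\to\gr_{\deg}A.
\]
Let $N$ be its kernel. The symbol of a nonzero element $a\in A$ lies in $N$
exactly when $\deg a<v(a)$. As $v\ne\deg$, we have $N\ne0$.

\medskip\noindent
{\bf Step 1. The tangent cone.}
Let $T$ be the tangent cone of $Y$ at $v$. Its points are the germs of
affinely parametrized paths which start at $v$ and stay in a cell of $Y$.
It is a union of pointed polyhedral cones, one for each cell containing
$v$, and it carries the weak topology. Each germ has the form
$\epsilon\mapsto\nu_{f,w+\epsilon u}$, where $\nu_{f,w}=v$ and $u\in\R^n$.

Suppose that $\nu_{f,w}=\nu_{f',w}=v$, and let $b$ and $b'$ be the symbols
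of $f$ and $f'$. For small $\epsilon>0$, only the terms of $f_i'$ of weight
$w_i$ contribute to its value under $\nu_{f,w+\epsilon u}$. Thus
\[
\nu_{f,w+\epsilon u}(f_i')=w_i+\epsilon\,\nu_{b,u}(b_i').
\]
By Lemma \ref{compare}, the pairs $(f,u)$ and $(f',u')$ define the same
germ if and only if $\nu_{b,u}=\nu_{b',u'}$ as functions on $B$. By
\eqref{Y}, the germ of $(f,u)$ lies in $Y$ if and only if $u_i\ge0$
whenever $w_i=\deg f_i$. This says that $u$ belongs to the cone
\[
C_b=\{u\in\R^n:\ u_i\ge0\ \text{ whenever }b_i\notin N\}.
\]

So $T$ is the set of functions $\nu_{b,u}$ on $B$, where $b$ is a
homogeneous basis and $u\in C_b$. Each $C_b$ is a finite union of cones of
$T$, and each cone of $T$ lies in some $C_b$. Continuity of the homotopies
below can therefore be checked on each $C_b$.

\medskip\noindent
{\bf Step 2. The descending directions.}
Let $h':T\to\R$ be the derivative of $h$ along germs, and put
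$T^-=\{h'<0\}$. We claim that $T^-$ is homotopy equivalent to the
descending link.

The function $h'$ is linear on each cone of $T$ and nonzero on each
extremal ray. Call a cone descending if $h'$ is negative on all its
extremal rays. The union of the descending cones, with the apex removed, is
the product of the descending link and $(0,\infty)$. Let $\sigma$ be a cone
which meets $T^-$ and is not descending. Choose $\rho$ in its relative
interior with $h'(\rho)>0$, and move each point of $\sigma\cap T^-$ in the
direction $-\rho$ until it reaches $\partial\sigma$. This does not increase
$h'$, and it is a deformation retraction of $\sigma\cap T^-$ onto
$\partial\sigma\cap T^-$. Doing this for all such cones, in order of
decreasing dimension, proves the claim.

The number $h(\nu_{f,w'})$ is a positive linear combination of the
coordinates of $w'$ arranged in increasing order. So it is strictly
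increasing in each coordinate of $w'$. Since it is also piecewise linear,
$h'(\nu_{b,u})$ is strictly increasing in each coordinate of $u$. In
particular $T^-$ contains
\[
Z=\{\nu_{b,u}:\ u\in C_b,\ u\ne0,\ u_i\le0\text{ for all }i\}.
\]

\medskip\noindent
{\bf Step 3. $Z$ is a deformation retract of $T^-$.}
For $0\le t\le1$ put $\psi_t(y)=\min(y,ty)$, and apply $\psi_t$ to vectors
coordinatewise. This function is non-decreasing, and it is superadditive
because it is a minimum of linear functions. So if $m\in\N^n$ and
$m\cdot u\le u_i'$, then
\[
m\cdot\psi_t(u)\le\psi_t(m\cdot u)\le\psi_t(u_i').
\]
By \eqref{ineq}, applied in both directions, the rule
$\nu_{b,u}\mapsto\nu_{b,\psi_t(u)}$ is well defined. It preserves each
$C_b$ and is continuous there. It preserves $T^-$ because
$\psi_t(y)\le y$, and it fixes $Z$. It is the identity for $t=1$, and for
$t=0$ it maps $T^-$ into $Z$.

\medskip\noindent
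{\bf Step 4. $Z$ is contractible.}
For a homogeneous basis $b$ put $J(b)=\{i:\ b_i\in N\}$. Call $b$
\emph{adapted} if the $b_i$ with $i\in J(b)$ generate the ideal $N$.

Let $b$ be any homogeneous basis. Apply Lemma \ref{kernel}(ii) to the
restriction of $\phi$ to the subalgebra generated by the $b_i$ with
$i\notin J(b)$. Replace these $b_i$ by the basis which the lemma provides,
and keep the others. The result is an adapted basis $b^*$ with
$J(b)\subseteq J(b^*)$. A vector $u\in C_b$ with non-positive coordinates
vanishes outside $J(b)$, so Lemma \ref{compare} gives
$\nu_{b,u}=\nu_{b^*,u}$ for all such $u$. Thus all of $Z\cap C_b$ is
represented in the single adapted basis $b^*$.

For an adapted basis $b$, let $\chi$ be the vector with $\chi_i=-1$ for
$i\in J(b)$ and $\chi_i=0$ otherwise. It is nonzero because $N\ne0$. In
particular $Z$ is nonempty. For $\nu_{b,u}\in Z$ with $b$ adapted, define
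\[
\Phi_t(\nu_{b,u})=\nu_{b,\,(1-t)u+t\chi},\qquad 0\le t\le1.
\]
The vector $(1-t)u+t\chi$ is nonzero, non-positive and supported in $J(b)$,
so this point lies in $Z$.

Let $b'$ be another adapted basis, with vector $\chi'$, and let $m$ be a
multidegree occurring in $b_i'$ written in the basis $b$. If $i\in J(b')$,
then $b_i'$ lies in the ideal generated by the $b_j$ with $j\in J(b)$, so
$m\cdot\chi\le-1$. For the other indices $i$ we have $m\cdot\chi\le0$.
Hence in all cases
\[
m\cdot\chi\le\chi_i'.
\]
By \eqref{ineq} and symmetry, $\nu_{b,\chi}=\nu_{b',\chi'}$. If in addition
$\nu_{b,u}=\nu_{b',u'}$, then $m\cdot u\le u_i'$ as well, and so
\[
m\cdot\big((1-t)u+t\chi\big)\le(1-t)u_i'+t\chi_i'.
\]
Again by \eqref{ineq} and symmetry, $\Phi_t$ is well defined. It is
continuous on each $Z\cap C_b$, as one sees by computing it in the basis
$b^*$. The map $\Phi_0$ is the identity and $\Phi_1$ is constant. So $Z$ is
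contractible, and by Steps 2 and 3 so is the descending link. \qed

\end{document}
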